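# On quantum-computable cryptography when P = NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study cryptographic primitives whose keys, inputs and outputs are classical but which are evaluated on a quantum computer. We construct a classical oracle relative to which $\mathsf P=\mathsf{NP}$ and there are such one-way permutations, trapdoor permutations, collision-resistant hash functions and indistinguishability obfuscation. The obfuscator handles quantum circuits with arbitrary oracle gates, and security holds against subexponential-size quantum circuits with quantum advice. This answers all three parts of a question of Kretschmer, Qian and Tal. The main tool is a lemma on bits encoded by Forrelation: a quantum algorithm that queries small-depth circuits of the encoding accepts with a probability that is close to a low-degree polynomial in the encoded bits.

## 1 Introduction

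This paper is about how much cryptography could survive a proof that $\mathsf P=\mathsf{NP}$. For classical computers very little survives, since an $\mathsf{NP}$ algorithm inverts any efficiently computable function. This argument breaks down if evaluating the function requires a quantum computer, as a guessed preimage can then no longer be checked classically.

A primitive is called *quantum-computable* if it is an ordinary classical primitive, except that its functions are evaluated by bounded-error quantum algorithms. Such a primitive needs no quantum communication and no long-term quantum memory. We cannot hope to prove at present that these objects exist, so we ask which of them can exist relative to an oracle that makes $\mathsf P=\mathsf{NP}$. A computation in the polynomial hierarchy is a small-depth circuit in the bits of the oracle, and the question thus leads to lower bounds for quantum algorithms that query such circuits.

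**Previous work.** Kretschmer [Kre21] gave a unitary oracle relative to which $\mathsf{BQP}=\mathsf{QMA}$ and pseudorandom states exist. Kretschmer, Qian, Sinha and Tal [KQST23] obtained single-copy pseudorandom states together with $\mathsf P=\mathsf{NP}$ relative to a classical oracle.

The main tool for hiding information from the polynomial hierarchy is Aaronson's Forrelation problem [Aar10], which Raz and Tal [RT22] proved hard for small-depth circuits. Aaronson, Ingram and Kretschmer [AIK22] used it as a code, writing each bit of a table as one instance of Forrelation. They proved that the OR of the encoded bits is hard for $\mathsf{BQP}^{\mathsf{PH}}$.

The work closest to ours is by Kretschmer, Qian and Tal [KQT25]. They used this code to construct an oracle with $\mathsf P=\mathsf{NP}$ and quantum-computable trapdoor one-way functions. Their proof resamples one out of many independent parts of the table, and they point out that it does not apply even to a random permutation. They asked whether one can also get quantum-computable

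1. collision resistance,
2. one-way permutations, or
3. indistinguishability obfuscation together with one-way functions.

One should not expect to get these from their theorem by standard reductions. For instance, collision resistance has no quantum fully black-box construction even from trapdoor permutations [HY20].

More recent papers go in other directions. Cakan [Cak26] gives a classical oracle with $\mathsf P=\mathsf{QCMA}$ and several primitives that use quantum states. Barhoush and Behera [BB26] obtain public-key encryption relative to a unitary oracle, and Goldin, Lombardi and Morimae [GLM26] obtain proofs of quantumness when $\mathsf P=\mathsf{NP}$. None of these three worlds has quantum-computable one-way functions. As far as we know, all three parts of the question have remained open.

**Our results.** We answer the three parts positively with a single classical oracle (Theorem 7.1), and in each case we get more than was asked for. The permutations come also in a trapdoor version with pseudorandom public keys. The hash functions are collapsing in the sense of Unruh [Unr16]. The obfuscator applies to every bounded-error quantum circuit with oracle gates, including circuits that run the obfuscator or the algorithm for $\mathsf{NP}$. Adversaries may have subexponential size and quantum advice that depends on the entire oracle.

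We also prove a general query lower bound (Theorem 5.1). If a partial Boolean function has large approximate degree, then its encoded version is hard for $\mathsf{BQP}^{\mathsf{PH}}$, provided the instances of Forrelation are long enough.

**Techniques used.** We make the polynomial method available. The acceptance probability of the adversary is a linear combination of small-depth circuits. The coefficients are huge, so it does not help that each circuit has small advantage in guessing one encoded bit. However, by an XOR lemma of the kind proved by Girish, Raz and Zhan [GRZ21], the dependence of a circuit on $r$ encoded bits jointly decays exponentially in $r$. For moderately large $r$ this beats the coefficients, and what remains is a low-degree polynomial. The approximation holds for every table, so no independence between the entries is needed.

Two further steps are required. The tables of the obfuscator depend on the oracle itself, and we remove them one level at a time. To handle advice we use many independent copies of each primitive and bound a high moment of the advantage.

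**Outline of the paper.** Section 2 contains definitions and facts about circuits and polynomials, and Section 3 describes the oracle. Section 4 proves the degree lemma, which gives the query lower bound in Section 5. Section 6 extends the lemma to many levels and many copies, and Section 7 derives security. Section 8 has some closing remarks. The XOR lemma is proved in Appendix A.

## 2 Preliminaries

Logarithms are to base 2. Polynomials in Boolean variables are taken to be multilinear. A real polynomial is *bounded* if its absolute value is at most 1 on all Boolean inputs.

### 2.1 The primitives

Quantum circuits use oracle gates and a fixed finite universal gate set that includes the Hadamard and Toffoli gates. The *size* of an oracle circuit, classical or quantum, is the length of its description, and descriptions may be padded. A circuit of size $T$ has at most $T$ gates and $T$ inputs or qubits, and it queries strings of length at most $T$.

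An *adversary* is a quantum oracle circuit together with an advice state, which may depend on the oracle in any way. A primitive with security parameter $\lambda$ is *secure* if, for some $\delta>0$ and all large $\lambda$, no adversary of size $2^{\lambda^\delta}$ has advantage above $2^{-\lambda^\delta}$.

A function is *quantum-computable* if a uniform polynomial-time quantum oracle algorithm outputs its value with probability at least $2/3$ on every input. Repetition makes the error exponentially small. All functions below are required to be quantum-computable, with any random coins counted as inputs.

- A *one-way permutation* is a length-preserving bijection that is hard to invert on a uniform string of length $\lambda$.
- A family of *trapdoor permutations* consists of key generation, evaluation and inversion. A public key specifies a permutation of all strings of some length, and the trapdoor gives its inverse. With only the public key it is hard to invert at a uniform point.
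- A *collapsing hash function* is a family of length-halving functions $h_s$ with a uniform public key $s$. The adversary gets $s$ and submits a register $X$. The challenger measures $h_s(X)$ and returns the outcome and $X$. It is hard to tell whether the challenger also measured $X$ itself.
- An *indistinguishability obfuscator* maps a quantum oracle circuit $C$ of size at most $\lambda$, and random coins, to a classical string. If $C$ computes a Boolean function with error at most $1/3$ on every input, then an evaluation procedure computes this function from the string. The obfuscations of two circuits that compute the same function are hard to distinguish.

Collapsing implies collision resistance [Unr16]. An adversary that has found a collision $v,v'$ submits $(|v\rangle+|v'\rangle)/\sqrt2$ and tests whether this state comes back.

### 2.2 Small-depth circuits

Boolean circuits without oracle gates have AND and OR gates of unbounded fan-in, negations at the inputs, and output in $\{0,1\}$. Their size is the number of gates, inputs included. We need one fact about them. It is due to Tal and rests on the multi-switching lemma [Hås14, IMP12].

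**Lemma 2.1** ([Tal17], see also [RT22]). *There is an absolute constant $c_0$ such that if $f$ is computed by a circuit of size $S\ge2$ and depth $d$, then for every $k\geq 1$ its Fourier coefficients satisfy*
$$\sum_{|U|=k}|\hat f(U)|\le (c_0\log S)^{dk}.$$

**Definition 2.2.** A real function is *$(w,d)$-simple* if it equals $\sum_j\gamma_jf_j$, where $\sum_j|\gamma_j|\le2^w$ and each $f_j$ has a circuit of size at most $2^w$ and depth at most $d$.

Quantum algorithms give simple functions through the following standard facts.

**Lemma 2.3.** *A quantum circuit that makes $T$ queries accepts the advice state $\rho$ with probability $\operatorname{Tr}(\rho W)$, where $0\preceq W\preceq I$ and the entries of $W$ are polynomials of degree at most $2T$ in the queried bits.*

*The absolute values of the coefficients of a bounded polynomial of degree $D$ on $\{0,1\}^K$ sum to at most $(2K+2)^D$.*

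*Proof.* The first part is the polynomial method of [BBC+01]. For the second, there are at most $(K+1)^D$ coefficients, and each is a signed sum of at most $2^D$ values of the polynomial. ∎

We call $W$ the *acceptance operator*.

### 2.3 Distributions that polynomials cannot tell apart

**Definition 2.4.** Two distributions $\nu,\nu'$ on Boolean strings are *$\epsilon$-close* if $|\mathbb E_\nu p-\mathbb E_{\nu'}p|\le\epsilon D^4$ for every $D\ge1$ and every bounded polynomial $p$ of degree at most $D$.

Closeness satisfies the triangle inequality and is preserved by taking mixtures. Distributions at statistical distance $\epsilon$ are $2\epsilon$-close.

We need two examples. The first is the block sensitivity argument of Nisan and Szegedy [NS94]. The second is a weak form of Zhandry's bounds for small-range distributions [Zha12, Zha15]. We include proofs since we need the statements for arbitrary bounded polynomials. Both use the Markov brothers' inequality: a univariate polynomial $q$ of degree $D$ satisfies $\max|q'|\le (2D^2/L)\max|q|$ on an interval of length $L$.

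**Lemma 2.5.** *Suppose that the strings $a^1,\dots,a^r$ differ from $a^0$ on pairwise disjoint sets of positions. Then $a^i$, for a uniform $i\in[r]$, is $(2/r)$-close to $a^0$.*

*Proof.* Start with $a^0$ and make each of the $r$ changes independently with probability $t$. The expected value of $p$ is a polynomial $q(t)$ of degree at most $D$, with $|q|\le1$ on $[0,1]$. Hence $|\sum_i(p(a^i)-p(a^0))|=|q'(0)|\le2D^2$. ∎

Let $X,Y$ be finite sets. Partition $X$ according to the values of a uniform function $X\to[r]$ and give each class a label in $Y$. The labels are either uniform and independent or, if $|Y|\ge|X|$, uniform and distinct. Fix one of these two rules. Let $\mathcal D_r$ be the distribution of the resulting function $X\to Y$, and let $\mathcal D_\infty$ be the distribution when all classes are singletons.

**Lemma 2.6.** *Suppose that $|P(f)|\le1$ for all $f:X\to Y$, and that $P$ is a sum of terms each depending on at most $D\geq 1$ values of $f$. Then $|\mathbb E_{\mathcal D_r}P-\mathbb E_{\mathcal D_\infty}P|\le8D^4/r$.*

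*Proof.* Take a term that depends on $j\le D$ points. A given partition of these points into $b$ classes occurs with probability $r(r-1)\cdots(r-b+1)/r^j$. Given the partition, the distribution of the labels does not depend on $r$. Thus $\mathbb E_{\mathcal D_r}P=q(1/r)$ for a polynomial $q$ of degree at most $D$, and $q(0)=\mathbb E_{\mathcal D_\infty}P$.

Put $r_0=2D^2$ and let $K$ be the maximum of $|q|$ on $[0,1/r_0]$. On this interval $|q'|\le r_0^2K$, and every point is within $1/(2r_0^2)$ of a point where $|q|\le1$. So $K\le1+K/2$, and therefore $|q'|\le8D^4$. This gives the lemma for $r\ge r_0$. For smaller $r$ the claimed bound exceeds 2. ∎

## 3 The oracle

As in [AIK22, KQT25], the oracle $\mathcal O$ has two parts. We set $\mathcal O(0\alpha)=A(\alpha)$ and $\mathcal O(1\alpha)=B(\alpha)$. The part $A$ contains encoded tables, and $B$ makes $\mathsf{NP}$ easy.

### 3.1 Encoding one bit

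Let $N$ be a power of two and let $H$ be the symmetric $N\times N$ Walsh–Hadamard matrix, with entries $\pm N^{-1/2}$. A *block* is a string $x=(x',x'')\in\{\pm1\}^{2N}$, and we write
$$\operatorname{forr}(x)=\langle x',Hx''\rangle/N.$$

For $t\in[0,1]$ we define a distribution $\mu_t$ on blocks. First draw a centered Gaussian vector $z=(z',z'')$ with covariance matrix
$$\begin{pmatrix}I&tH\\ tH&I\end{pmatrix}.$$
Then draw the bits $x_j$ independently with means $\varphi(z_j)$, where $\varphi(z)=\frac12\sin z$. In particular $\mu_0$ is uniform, and $z''=Hz'$ when $t=1$.

A bit $b$ is encoded by a sample from $\mu_b$, and a string $a\in\{0,1\}^M$ by a sample from $\mu_a=\mu_{a_1}\times\dots\times\mu_{a_M}$. A block *represents* 0 if $\operatorname{forr}(x)\le0.02$, and it represents 1 if $\operatorname{forr}(x)\ge0.07$. There is an efficient one-query quantum algorithm that accepts with probability $(1+\operatorname{forr}(x))/2$ [AA18]. A represented bit can thus be read with error $2^{-j}$ using $O(j)$ queries.

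**Lemma 3.1.** *A sample from $\mu_b$ represents $b$ except with probability $5000/N$.*

*Proof.* Under $\mu_0$ the mean of $\operatorname{forr}$ is 0 and the variance is $1/N$.

Standard Gaussians $Z,Z'$ with correlation $\theta$ satisfy $\mathbb E[\sin Z\sin Z']=e^{-1}\sinh\theta$. The mean under $\mu_1$ is hence $\sqrt N\sinh(N^{-1/2})/(4e)>0.09$.

For the variance, write $x=\varphi(z)+\xi$. Given $z$, the three terms of $\langle x',Hx''\rangle$ that contain $\xi$ are uncorrelated, with variances at most $N/4$, $N/4$ and $N$. The conditional mean of $\operatorname{forr}$ is $\langle\varphi(z'),H\varphi(Hz')\rangle/N$. Its gradient has norm at most $1/(2\sqrt N)$, so its variance is at most $1/(4N)$ by the Gaussian Poincaré inequality. The total variance is below $2/N$, and we apply Chebyshev's inequality with deviation $0.02$. ∎

Next comes the XOR lemma. The distribution in [GRZ21] depends on the number of copies, while we need one distribution that works for all numbers of copies. We therefore give a proof in Appendix A. Write $a^R=\prod_{i\in R}a_i$.

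**Lemma 3.2.** *Let $f$ be a circuit of size $S\geq 2$ and depth $d$ on $M$ blocks, and write $\mathbb E_{x\sim\mu_a}f(x)=\sum_{R\subseteq[M]}c_Ra^R$ for $a\in\{0,1\}^M$. Then*
$$|c_R|\le\left(\frac{(c_0\log S)^{2d}}{\sqrt N}\right)^{|R|}.$$

### 3.2 Making NP easy

We put $B(\alpha)=1$ exactly when $\alpha$ has the form $Z10^j$, where $Z$ is a classical oracle circuit of size at most $\sqrt{|\alpha|}$ that is satisfiable relative to $\mathcal O$. This only refers to shorter strings, so $B$ is determined by $A$. The answers of $\mathcal O$ on strings of length at most $\ell$ depend only on the values of $A$ on strings shorter than $\ell$.

**Lemma 3.3.** *For every $A$ we have $\mathsf P^{\mathcal O}=\mathsf{NP}^{\mathcal O}$. For $\ell\ge16$, each answer $\mathcal O(\alpha)$ with $|\alpha|\le\ell$ is computed from the bits of $A$ by a circuit of size $2^{4\ell}$ and depth $O(\log\log\ell)$.*

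*Proof.* Satisfiability of oracle circuits is complete for $\mathsf{NP}^{\mathcal O}$, and one padded query decides it.

A circuit $Z$ is satisfiable if there are an input and a list of oracle answers that make it accept, such that all these answers are correct. This is an OR of at most $2^{2\sqrt\ell}$ ANDs of answers, or negated answers, on strings of length at most $\sqrt{|\alpha|}$. We include this formula and its dual once for each $\alpha$ of length at most $\ell$. This uses at most $2^{4\ell}$ gates, and the recursion has depth $O(\log\log\ell)$. ∎

### 3.3 The tables

The *levels* are the numbers $16,256,\dots$, each being the square of the previous one. We sample them in increasing order. Level $n$ is stored on strings longer than $n$, so the answers of $\mathcal O$ on strings of length at most $n$ are known when we reach it.

At level $n$ we read each $C\in\{0,1\}^n$ as a quantum oracle circuit with one output bit, and invalid descriptions as the constant 0. On $v\in\{0,1\}^n$ the circuit uses as many input bits as it needs. Independently for all $C$ and $v$, we let $\tau(C,v)$ be the majority of $100n+1$ runs of $C^{\mathcal O}(v)$.

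Then, independently for each *salt* $s\in\{0,1\}^n$, we sample the following tables.

- **Hashing.** A uniform function $h_s:\{0,1\}^{2n}\to\{0,1\}^n$.
- **Permutations.** A uniform function $G_s:\{0,1\}^n\to\{0,1\}^{2n}$ and, for each $pk\in\{0,1\}^{2n}$, an independent uniform permutation $F_s(pk,\cdot)$ of $\{0,1\}^n$. For $td\in\{0,1\}^n$ we put $I_s(td,\cdot)=F_s(G_s(td),\cdot)^{-1}$.
- **Obfuscation.** A uniform injection $\pi_s:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^{3n}$. We put $V_s(e,v)=\tau(C,v)$ if $e=\pi_s(C,r)$ for some $C$ and $r$, and $V_s(e,v)=0$ otherwise.

These are the usual idealized primitives. Obfuscation by random names goes back to [BGI+12], see also [AS16].

Let $a_s$ be the string of all tables for the salt $s$, padded with zeros to length $2^{5n}$. Let $a$ be the concatenation of the $a_s$, which has length $M_n=2^{6n}$. We encode $a$ with $N_n=2^{24n}$ and store the blocks in $A$ on the strings of length $30n+1$. On all other strings $A$ is 0.

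**Lemma 3.4.** *With probability 1, the following holds for all large levels $n$. Every block represents its bit. Whenever $C^{\mathcal O}(v)$ outputs some value with probability at least $2/3$, this value is $\tau(C,v)$.*

*Proof.* By Lemma 3.1 and Hoeffding's inequality, level $n$ fails with probability at most $5000\cdot2^{-18n}+2^{2n}e^{-5n}$. This is summable, so the Borel–Cantelli lemma applies. ∎

## 4 The degree lemma

We now show that averaging a simple function over the encoding gives, up to a small error, a low-degree polynomial. For later use the function may depend on further bits $y$.

**Lemma 4.1.** *Let $\Phi(x,y)$ be $(w,d)$-simple, where $w\geq 1$ and $x$ consists of $M$ blocks. Suppose that*
$$M(c_0w)^{2d}\le\sqrt N/2. \tag{1}$$
*Write $\mathbb E_{x\sim\mu_a}\Phi(x,y)=\sum_Rc_R(y)a^R$. Then each $c_R$ is $(w+|R|,d)$-simple, and for all $y$, all $a\in\{0,1\}^M$ and all integers $D\ge0$,*
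$$\Big|\mathbb E_{x\sim\mu_a}\Phi(x,y)-\sum_{|R|\le D}c_R(y)a^R\Big|\le2^{w-D}.$$

**Remark.** The total weight $2^w$ may be far larger than $N$. Only its logarithm enters condition (1) and the degree.

*Proof.* By Möbius inversion,
$$c_R(y)=\sum_{U\subseteq R}(-1)^{|R\setminus U|}\,\mathbb E_{x\sim\mu_{1_U}}\Phi(x,y),$$
where $1_U$ is the indicator vector of $U$. This is a combination of restrictions of $\Phi$ with total weight at most $2^{|R|}$, which proves the first claim.

Now fix $y$ and apply Lemma 3.2 to each circuit in $\Phi$. By (1) we get $|c_R(y)|\le2^w(2M)^{-|R|}$. There are at most $M^r$ sets of size $r$, so the omitted terms sum in absolute value to at most $\sum_{r>D}2^{w-r}=2^{w-D}$. ∎

## 5 The lower bound for query complexity

Let $f$ be a partial Boolean function on $M$ bits. Let $\widetilde{\deg}(f)$ be the least degree of a polynomial that is within $1/3$ of $f$ on its domain and takes values in $[-1/3,4/3]$ on the whole cube. The input to $f\circ\mathrm{Forr}$ consists of $M$ blocks that represent a string $a$ in the domain of $f$, and the task is to output $f(a)$.

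**Theorem 5.1.** *Let $N\ge M^4$ be sufficiently large and let $S\ge2$. Suppose that a quantum algorithm computes $f\circ\mathrm{Forr}$ with error $1/4$ by making $T\geq 1$ queries to a list of at most $S$ bits, each computed from the input by a circuit of size $S$ and depth $d$. Then*
$$T\log S=\Omega\big(\min\{\widetilde{\deg}(f),\,N^{1/(8d+8)}\}\big).$$

*Proof.* By Lemma 2.3 the acceptance probability $\Phi$ is $(w,d+1)$-simple for $w=\lceil6T\log S\rceil$. If $(c_0w)^{2d+2}>N^{1/4}/2$, then $w=\Omega(N^{1/(8d+8)})$ and we are done.

Otherwise (1) holds with depth $d+1$, and $\mathbb E_{\mu_a}\Phi$ is everywhere within $1/32$ of a polynomial of degree $w+5$. The expectation lies in $[0,1]$. By Lemma 3.1 it is within $1/4+5000M/N$ of $f(a)$ on the domain of $f$. Hence $\widetilde{\deg}(f)\le w+5$. ∎

A $\mathsf{BQP}^{\mathsf{PH}}$ algorithm has constant $d$, and $T\log S$ polylogarithmic in $N$. It can thus only compute $f\circ\mathrm{Forr}$ when $\widetilde{\deg}(f)$ is polylogarithmic in $N$.

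## 6 Many levels and many salts

Two things keep us from applying Lemma 4.1 directly to an attack on level $n$. The higher levels contain the outputs of circuits that decode level $n$, and the advice depends on the oracle. We deal with these in turn.

Throughout this section $n$ is a sufficiently large level, and the blocks of all lower levels are fixed arbitrarily. All estimates are uniform in this choice.

### 6.1 Removing the higher levels

Take any $a\in\{0,1\}^{M_n}$, whether or not it is a legal list of tables. Let $\mathcal O_a$ be the random oracle obtained by encoding $a$ at level $n$ and then sampling the higher levels as in Section 3.3. Put $\ell=\lceil2^{n^{2/3}}\rceil$.

**Lemma 6.1.** *Let $\Psi$ be a product of at most $\ell$ oracle answers on strings of length at most $\ell$. There is a polynomial $p$ of degree $2^{o(n)}$ such that $|\mathbb E\,\Psi(\mathcal O_a)-p(a)|\le2^{-\ell}$ for all $a\in\{0,1\}^{M_n}$.*

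*Proof.* Only levels $m\le\ell$ matter, and at most $\log n$ of them lie above $n$. For such a level $m>n$, let $y$ denote the blocks of the levels from $n$ up to, but not including, $m$. Let $q_{C,v}(y)$ be the probability that $\tau(C,v)=1$ at level $m$. This is a bounded polynomial of degree at most $202\ell^2$ in the oracle answers on strings of length at most $m$. By Lemmas 2.3 and 3.3, both $\Psi$ and all the $q_{C,v}$ are $(\ell^4,d_0)$-simple functions of the blocks, with $d_0=O(\log n)$.

We average out the levels from the top, starting with $\Phi=\Psi$. Suppose that $m>n$ is the highest remaining level, with blocks $x$. Suppose also that the current function $\Phi(x,y)$ is $(w,d)$-simple, where $w\ge\ell^4$ and $d\ge d_0$. Let $b$ be the string of tables at level $m$. We apply Lemma 4.1 with $D=2w$, and check condition (1) below. It shows that $\mathbb E[\Phi\mid y]$ is within $2^{-w}$ of
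$$\Phi'(y)=\sum_{|R|\le2w}c_R(y)\,\mathbb E[b^R\mid y].$$

The functions $h_s,G_s,F_s,\pi_s$ of level $m$ are independent of $y$ and $\tau$. Once they are fixed, each bit of $b$ is a constant or a bit of $\tau$. The bits of $\tau$ are independent given $y$. Therefore $\mathbb E[b^R\mid y]$ is an average of terms, each of which is 0 or a product of at most $2w$ of the functions $q_{C,v}$.

Multiplying out, $\Phi'$ is a combination of circuits of depth at most $d+1$ and size at most $2^w+2w2^{\ell^4}+1$. The total weight is at most
$$(M_m+1)^{2w}\cdot2^{3w}\cdot2^{2w\ell^4}\le2^{w\ell^5}.$$
Thus $\Phi'$ is $(w\ell^5,d+1)$-simple, and we continue with $\Phi'$ in place of $\Phi$. When only level $n$ remains, a last application of Lemma 4.1 with $D=2w$ gives $p$.

During the whole process $w\le\ell^{5\log n+4}$ and $d=O(\log n)$. Hence
$$(c_0w)^{2d}=2^{O(n^{2/3}\log^2n)}.$$
Since $\sqrt{N_m}/M_m\ge2^{6n}$ for $m\geq n$, condition (1) holds at every step. The final degree is $2w=2^{o(n)}$. Averaging does not increase the earlier errors, so the total error is at most $(1+\log n)2^{-\ell^4}\le2^{-\ell}$. ∎

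### 6.2 Removing the advice

Fix also the table $\tau$ of level $n$. The strings $a_s$ are then independent and identically distributed, and given $a$ the oracle is distributed as $\mathcal O_a$. Put $T=2^{\sqrt n}$.

In the next definition, $\sigma$ stands for the tables of one salt and $u$ for the data of the challenger.

**Definition 6.2.** A *game* consists of the following.

- A distribution $\nu$ on pairs $(\sigma,u)$, where $\sigma$ is distributed as $a_s$ and $u$ has at most $2^{3n}$ bits.
- Hermitian matrices $Q_s(\mathcal O,\sigma,u)$, one for each salt, of a common dimension at most $2^T$. Their entries are polynomials of degree at most $T^2$ in $\sigma$, $u$ and the oracle answers on strings of length at most $T$. Their operator norm is at most 1 for all Boolean values of these variables.

The game is *safe* if there is a distribution $\nu'$ that is $2^{-n/5}$-close to $\nu$ and satisfies
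$$\mathbb E_{\nu'}[Q_s(\mathcal O,\sigma,u)\mid\sigma]=0 \tag{2}$$
for every $s$ and every fixed $\mathcal O$. The *advantage operator* of the game is
$$\bar Q=\mathbb E_s\,\mathbb E_{u\sim\nu(\cdot\mid a_s)}\,Q_s(\mathcal O,a_s,u).$$

The norm of $\bar Q$ bounds the advantage for all advice states at once. Salting and the reduction to many instances are known tools against quantum advice [CGLQ20], and so is replacing the advice by the maximally mixed state [Aar05]. For polynomials, the required product bound comes from taking a tensor power of a signed measure, as in [She12].

**Lemma 6.3.** *For a safe game, $\Pr[\|\bar Q\|>2^{-n/24}]\le2^{-4T}$, where the probability is over $a$ and $\mathcal O_a$.*

*Proof.* Let $k=4T$. As $k$ is even, $\|\bar Q\|^k\le\operatorname{Tr}\bar Q^k$. For salts $s_1,\dots,s_k$ define
$$\Phi(\mathcal O,a,u_1,\dots,u_k)=\operatorname{Re}\operatorname{tr}\prod_{j=1}^kQ_{s_j}(\mathcal O,a_{s_j},u_j),$$
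where $\operatorname{tr}$ is the trace divided by the dimension. Let $g(a,u_1,\dots,u_k)$ be the expectation of $\Phi$ over $\mathcal O=\mathcal O_a$. Then $|g|\le1$ everywhere, and
$$\mathbb E\operatorname{Tr}\bar Q^k\le2^T\,\mathbb E\,g. \tag{3}$$
On the right, the salts are uniform and independent. The $u_j$ are drawn from $\nu(\cdot\mid a_{s_j})$, independently given $a$.

Fix the salts. The polynomial $\Phi$ is bounded, has degree at most $4T^3$, and has at most $2^{T+2}$ variables. By Lemma 2.3 its coefficients have total weight at most $2^{T^5}$. Each monomial is a monomial in $a,u_1,\dots,u_k$ times a product of oracle answers, and we apply Lemma 6.1 to this product. Since $\ell\ge T^6$, we find that $g$ is everywhere within $2^{-kn}$ of a polynomial $p$ of degree $D=2^{o(n)}$. In particular $|p|\le2$ on the whole cube.

Let $J$ be the set of indices $j$ whose salt occurs only once, and suppose that $|J|\ge k/2$. Condition on the tables of all salts outside $\{s_j:j\in J\}$, and on $u_j$ for $j\notin J$. The pairs $(a_{s_j},u_j)$ with $j\in J$ are still independent with distribution $\nu$.

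The string $u_j$ occurs in only one factor of $\Phi$, and it does not affect the distribution of $\mathcal O_a$. By (2), integrating $g$ against $\nu'$ in any one of these pairs therefore gives 0, whatever the values of the other pairs. It follows that
$$\int g\,d\nu^{\otimes J}=\int g\,d(\nu-\nu')^{\otimes J}.$$

Replacing $g$ by $p$ on the right costs at most $2^k2^{-kn}$. We then integrate one pair at a time. Each step leaves a polynomial of degree at most $D$ in the remaining pairs, and it multiplies the bound on the absolute value by $D^42^{-n/5}\le2^{-n/6}$. The integral is thus at most
$$2\cdot2^{-kn/12}+2^{k-kn}\le3\cdot2^{-kn/12}.$$

If $|J|<k/2$, then more than $k/4$ of the salts repeat an earlier one. This has probability at most $2^k(k2^{-n})^{k/4}\le2^{-kn/12}$. By (3) we get $\mathbb E\operatorname{Tr}\bar Q^k\le2^{T+2-kn/12}$. Markov's inequality now bounds the probability in the lemma by $2^{T+2-kn/24}\le2^{-4T}$. ∎

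## 7 The security of the primitives

All the tools for the main theorem are now in place.

**Theorem 7.1.** *With probability 1, the oracle $\mathcal O$ satisfies $\mathsf P^{\mathcal O}=\mathsf{NP}^{\mathcal O}$, and relative to it there exist quantum-computable*

1. *collapsing, and hence collision-resistant, hash functions,*
2. *one-way permutations, and trapdoor permutations with pseudorandom public keys, and*
3. *indistinguishability obfuscation for quantum oracle circuits.*

*For all large $\lambda$, no adversary of size $2^{\lambda^{1/5}}$ with oracle-dependent quantum advice has advantage above $2^{-\lambda^{1/5}}$ against any of them.*

*Proof.* The collapse is Lemma 3.3. For security parameter $\lambda$, let $n$ be the least level with $n\ge\lambda$, so that $n=O(\lambda^2)$. The primitives are as follows.

- The hash function with key $s$ is $h_s$.
- A trapdoor is a uniform pair $(s,td)$, and its public key is $(s,G_s(td))$. Evaluation is by $F_s$ and inversion by $I_s$.
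- The obfuscation of $C$, padded to length $n$, is $(s,\pi_s(C,r))$ for uniform $s$ and $r$. It is evaluated by $V_s$.

For the one-way permutation on $\lambda$ bits we instead take the largest level with $4n\le\lambda$, so that $n>\sqrt\lambda/2$. We map the first $4n$ bits by $(s,pk,v)\mapsto(s,pk,F_s(pk,v))$ and leave the other bits unchanged.

By Lemma 3.4 all these functions are quantum-computable and correct from some level on. We discard the finitely many earlier levels, and let the one-way permutation be the identity on short strings.

We now write each attack by a circuit of size at most $T=2^{\sqrt n}$ as a game and show that it is safe. We drop the index $s$ from the tables. Tables that are not mentioned keep their distribution.

**Hashing.** Let $u$ be the table of a uniform injection $\{0,1\}^{2n}\to\{0,1\}^{5n}$, independent of $\sigma$. Let $W_0$ be the acceptance operator when the challenger measures $h(X)$. Let $W_1$ be the acceptance operator when it also measures $u(X)$ and discards the outcome. The challenger makes at most $6n$ direct queries to $\sigma$ and $u$, so $Q_s=W_0-W_1$ defines a game. Since $u$ is injective, measuring $u(X)$ is the same as measuring $X$. The collapsing advantage is thus at most $\|\bar Q\|$.

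View $(h,u)$ as one function with values in $\{0,1\}^{6n}$. It is within statistical distance $2^{-n}$ of a uniform function. By Lemma 2.6, with independent labels and $r=2^{n/4}$, a uniform function is $(8/r)$-close to $\mathcal D_r$.

Generate $\mathcal D_r$ from $r$ independent labels, and let $\nu'$ be the result of conditioning on their $h$-parts being distinct. This changes the distribution by at most $r^22^{-n}$. Altogether $\nu'$ is $(12\cdot2^{-n/4})$-close to $\nu$. Under $\nu'$ the value of $h$ determines the value of $u$, so the second measurement has no effect and $Q_s=0$. The game is safe.

**Distinguishing games.** The two remaining games have a common form. There are two distributions $\nu_0,\nu_1$ on pairs $(\sigma,c)$, where the challenge $c$ has $O(n)$ bits. The adversary gets $s$ and $c$, and its acceptance operator is $W_s(\mathcal O,c)$.

Draw a uniform bit $\beta$, draw $(\sigma,c)$ from $\nu_\beta$, and put $u=(\beta,c)$ and $Q_s=(-1)^\beta W_s(\mathcal O,c)$. This is a game, and the distinguishing advantage is at most $2\|\bar Q\|$. It is safe if $\nu_0$ and $\nu_1$ are both $2^{-n/5}$-close to one distribution $\nu_*$. Indeed, we get (2) by drawing $(\sigma,c)$ from $\nu_*$ independently of $\beta$.

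**Permutations.** In $\nu_0$ let $c=(pk,F(pk,v),v_1)$, where $pk=G(td)$, the strings $td$ and $v$ are uniform, and $v_1$ is the first bit of $v$. In $\nu_1=\nu_*$ let $c$ be uniform and independent of $\sigma$. We pass from $\nu_0$ to $\nu_1$ in four steps.

1. Draw the tables and an independent uniform $pk$. For each $td$, consider the change that sets $G(td)=pk$ and $I(td,\cdot)=F(pk,\cdot)^{-1}$. Making this change for a uniform $td$ gives $\nu_0$, and different values of $td$ affect disjoint positions. By Lemma 2.5 we may take $pk$ independent of the tables, at cost $2\cdot2^{-n}$.

2. Fix $pk$, $G$ and all permutations other than $f=F(pk,\cdot)$. At cost $2\cdot2^{-n}$ we may ignore the case that $pk$ is in the range of $G$. Then $I$ does not depend on $f$. Apply Lemma 2.6 with distinct labels and $r=|X|=|Y|=2^n$. Here $\mathcal D_\infty$ is a uniform permutation and $\mathcal D_r$ is a uniform function. For fixed $v$, each bit of $(\sigma,c)$ depends on at most one value of $f$. We may therefore make $f$ a uniform function, at cost $8\cdot2^{-n}$.

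3. Now $(f,f(v),v_1)$ can be generated by drawing a uniform triple $(f,y,b)$ and resetting $f(v)$ to $y$ for a uniform $v$ with $v_1=b$. By Lemma 2.5 we may omit the reset, at cost $4\cdot2^{-n}$.

4. We turn $f$ back into a permutation, at cost $8\cdot2^{-n}$.

Thus $\nu_0$ is $(24\cdot2^{-n})$-close to $\nu_1$, and the game is safe.

**Obfuscation.** Let $C_0,C_1\in\{0,1\}^n$ satisfy $\tau(C_0,\cdot)=\tau(C_1,\cdot)$. In $\nu_\beta$ let $c=\pi(C_\beta,r)$ for a uniform $r$.

To define $\nu_*$, draw the tables and a uniform $c$ outside the range of $\pi$, and then overwrite the row $V(c,\cdot)$ by $\tau(C_0,\cdot)$. Given $\beta$ and $r$, consider the change that erases the row $V(\pi(C_\beta,r),\cdot)$ and sets $\pi(C_\beta,r)=c$. The new $\pi$ is a uniform injection, and the new $V$ is its correct evaluation table. For a uniform $r$ we therefore get exactly $\nu_\beta$.

Different values of $r$ affect disjoint positions. By Lemma 2.5, both $\nu_0$ and $\nu_1$ are $(2\cdot2^{-n})$-close to $\nu_*$, and the game is safe.

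**Conclusion.** Given the lower levels and $\tau$, we have defined at most $2^{T+1}(2^{2n}+2)$ games at level $n$. Apply Lemma 6.3, a union bound and the Borel–Cantelli lemma. With probability 1, all games at all large levels satisfy $\|\bar Q\|\le2^{-n/24}$.

This gives collapsing and pseudorandom public keys. It also gives the security of the obfuscator, since by Lemma 3.4 circuits that compute the same function have equal rows in $\tau$.

Suppose next that an adversary inverts the trapdoor permutation with probability $\epsilon$. Given $(s,pk,y,b)$, run it and check its answer by evaluating $F_s$. If the answer is a preimage of $y$, accept when its first bit is $b$. Otherwise accept with probability $1/2$. Up to exponentially small evaluation errors, this accepts with probability $1/2+\epsilon/2$ under $\nu_0$ and $1/2$ under $\nu_1$. Hence $\epsilon=O(2^{-n/24})$.

Success in inverting can be checked, and $(s,pk,y)$ is pseudorandom. The same bound therefore holds for uniform $(s,pk,y)$, which is the security of the one-way permutation.

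These reductions increase the size only polynomially, and $n\ge\sqrt\lambda/2$ in all cases. This gives the stated bounds in terms of $\lambda$. ∎

## 8 Final words

Section 6 uses very little about the tables. Any other idealized primitive can be added to the oracle, as long as its tables have size $2^{O(n)}$, are sampled independently of the rest, and give safe games. Only $M_n$ and $N_n$ need to be adjusted.

We have not proved that every quantum query lower bound survives the encoding. Our argument transfers the bounds that hold for polynomials, and for partial functions these can be exponentially weaker [AB23]. It remains open whether approximate degree can be replaced by quantum query complexity in Theorem 5.1, even with a polynomial loss.

## References

[Aar05] S. Aaronson. Limitations of quantum advice and one-way communication. *Theory of Computing* 1, 2005.

[Aar10] S. Aaronson. BQP and the polynomial hierarchy. STOC 2010.

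[AA18] S. Aaronson and A. Ambainis. Forrelation: a problem that optimally separates quantum from classical computing. *SIAM J. Comput.* 47, 2018.

[AIK22] S. Aaronson, D. Ingram and W. Kretschmer. The acrobatics of BQP. CCC 2022.

[AB23] A. Ambainis and A. Belovs. An exponential separation between quantum query complexity and the polynomial degree. CCC 2023.

[AS16] G. Asharov and G. Segev. Limits on the power of indistinguishability obfuscation and functional encryption. *SIAM J. Comput.* 45, 2016.

[BS21] N. Bansal and M. Sinha. $k$-Forrelation optimally separates quantum and classical query complexity. STOC 2021.

[BGI+12] B. Barak, O. Goldreich, R. Impagliazzo, S. Rudich, A. Sahai, S. Vadhan and K. Yang. On the (im)possibility of obfuscating programs. *J. ACM* 59, 2012.

[BB26] M. Barhoush and A. Behera. Quantum Cryptomania with classical communication without one-way functions. arXiv:2610.32145, 2026.

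[BBC+01] R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM* 48, 2001.

[Cak26] A. Cakan. Classical oracle separation of QMA from the QCMA hierarchy and quantum cryptography even when P = QCMA. arXiv:2611.26574, 2026.

[CHHL19] E. Chattopadhyay, P. Hatami, K. Hosseini and S. Lovett. Pseudorandom generators from polarizing random walks. *Theory of Computing* 15, 2019.

[CGLQ20] K.-M. Chung, S. Guo, Q. Liu and L. Qian. Tight quantum time-space tradeoffs for function inversion. FOCS 2020.

[GRZ21] U. Girish, R. Raz and W. Zhan. Lower bounds for XOR of Forrelations. RANDOM 2021.

[GLM26] E. Goldin, A. Lombardi and T. Morimae. Quantum advantage has few complexity implications. arXiv:2611.05303, 2026.

[Hås14] J. Håstad. On the correlation of parity and small-depth circuits. *SIAM J. Comput.* 43, 2014.

[HY20] A. Hosoyamada and T. Yamakawa. Finding collisions in a quantum world: quantum black-box separation of collision-resistance and one-wayness. ASIACRYPT 2020.

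[IMP12] R. Impagliazzo, W. Matthews and R. Paturi. A satisfiability algorithm for $\mathsf{AC}^0$. SODA 2012.

[Kre21] W. Kretschmer. Quantum pseudorandomness and classical complexity. TQC 2021.

[KQST23] W. Kretschmer, L. Qian, M. Sinha and A. Tal. Quantum cryptography in Algorithmica. STOC 2023.

[KQT25] W. Kretschmer, L. Qian and A. Tal. Quantum-computable one-way functions without one-way functions. STOC 2025. arXiv:2411.02554.

[NS94] N. Nisan and M. Szegedy. On the degree of Boolean functions as real polynomials. *Computational Complexity* 4, 1994.

[RT22] R. Raz and A. Tal. Oracle separation of BQP and PH. *J. ACM* 69, 2022.

[She12] A. Sherstov. Strong direct product theorems for quantum communication and query complexity. *SIAM J. Comput.* 41, 2012.

[Tal17] A. Tal. Tight bounds on the Fourier spectrum of $\mathsf{AC}^0$. CCC 2017.

[Unr16] D. Unruh. Computationally binding quantum commitments. EUROCRYPT 2016.

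[Zha12] M. Zhandry. How to construct quantum random functions. FOCS 2012.

[Zha15] M. Zhandry. A note on the quantum collision and set equality problems. *Quantum Information and Computation* 15, 2015.

## A Proof of Lemma 3.2

We use Gaussian interpolation, which was applied to Forrelation in [BS21], and the random restriction argument of [CHHL19].

**Lemma 3.2 (restated).** *Let $f$ be a circuit of size $S\ge 2$ and depth $d$ on $M$ blocks, write $\mathbb E_{x\sim\mu_a}f(x)=\sum_Rc_Ra^R$, and put $L=(c_0\log S)^d$. Then $|c_R|\le(L^2/\sqrt N)^{|R|}$.*

*Proof.* The claim is clear for $R=\emptyset$, so let $r=|R|\ge1$. We identify $f$ with its multilinear extension from $\{\pm1\}^{2NM}$.

We first bound the derivatives of $f$ at a point $y$ with all $|y_j|\le1/2$. Let $\rho$ be the random restriction that, independently for each $j$, leaves the variable free with probability $1/2$ and otherwise fixes it to a sign with mean $2y_j$. By multilinearity, $\mathbb E_\rho f_\rho(x)=f(y+x/2)$. Comparing coefficients gives
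$$\partial_Uf(y)=2^{|U|}\,\mathbb E_\rho\widehat{f_\rho}(U).$$
Each $f_\rho$ has size at most $S$ and depth at most $d$, so Lemma 2.1 yields
$$\sum_{|U|=2r}|\partial_Uf(y)|\le4^rL^{2r}. \tag{4}$$

For $t\in[0,1]^M$, let $g(t)$ be the expectation of $f$ under $\mu_{t_1}\times\dots\times\mu_{t_M}$. Then $g(t)=\mathbb E_t f(\varphi(z))$, where $z$ is the underlying Gaussian vector. Define
$$\Delta_i=\sum_{j,k}H_{jk}\,\frac{\partial^2}{\partial z'_{ij}\,\partial z''_{ik}},$$
where $z'_i$ and $z''_i$ are the two halves of the $i$th block of $z$.

Every trigonometric polynomial $P$ satisfies
$$\frac{\partial}{\partial t_i}\mathbb E_tP=\mathbb E_t\Delta_iP.$$
To see this it suffices to take $P(z)=\exp(\sqrt{-1}\,\langle\omega,z\rangle)$. Then
$$\mathbb E_tP=\exp\Big(-\tfrac12\|\omega\|^2-\sum_it_i\langle\omega'_i,H\omega''_i\rangle\Big),$$
and both sides equal $-\langle\omega'_i,H\omega''_i\rangle\,\mathbb E_tP$.

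The function $f\circ\varphi$ is a trigonometric polynomial, and hence
$$\partial_Rg(t)=\mathbb E_t\Big[\Big(\prod_{i\in R}\Delta_i\Big)(f\circ\varphi)\Big].$$
Expand the product. Each term differentiates once in each variable of a set $U$ of size $2r$, and different terms have different sets $U$. The entries of $H$ contribute $N^{-r/2}$ in absolute value, and the factors $\varphi'$ contribute at most $4^{-r}$. By (4) we get $|\partial_Rg(t)|\le(L^2/\sqrt N)^r$.

Finally,
$$c_R=\sum_{U\subseteq R}(-1)^{|R\setminus U|}g(1_U)=\int_{[0,1]^R}\partial_Rg(t)\,dt,$$
where $t_i=0$ for $i\notin R$. The same bound therefore holds for $c_R$. ∎
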